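\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newenvironment{Proof}{\par\medskip\noindent{\em Proof.}}{\hspace*{\fill}$\square$\par\medskip}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HO}{\mathcal{H}_0}
\newcommand{\K}{\mathcal{K}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\Nn}{\mathfrak{N}}
\newcommand{\Om}{\Omega}

\begin{document}
\title{Finite Statistics without Particles for Sectors in Theories with a Mass Gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fredenhagen has shown that a superselection sector has finite statistics if its energy-momentum spectrum begins with an isolated mass shell. We prove that a gap above the vacuum is enough. In such a theory, every positive energy representation which is localizable in double cones or in space-like cones is a direct sum of irreducible representations with finite statistics. The result holds in every space-time dimension $d\ge2$, and it includes braid group statistics. We assume neither Lorentz covariance nor any phase space condition. Besides the gap, we need duality for wedges, and either duality for slabs or the Bisognano-Wichmann property in the vacuum sector. The main step is an approximate version of Borchers' commutation relation for a relative modular conjugation, which remains available when no conjugate charge is known to exist.
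\end{abstract}

\section*{Introduction}

Fredenhagen has shown~\cite{F81} that a massive particle has an antiparticle and obeys statistics of finite order. Together with Buchholz he extended this to charges localized in space-like cones~\cite{BF}. Much of superselection theory rests on such finiteness. It gives the conjugate charge~\cite{DHR}, it enters the connection between spin and statistics, and it is the hypothesis under which a compact gauge group can be reconstructed~\cite{DR}.

The arguments of~\cite{F81,BF} start from an isolated mass shell in the charged sector. They say nothing about a sector whose spectrum begins with a continuum, unless that sector is already known to be composed of particle sectors. Whether infinite statistics can be excluded on general grounds has been asked since the work of Doplicher, Haag and Roberts, see~\cite{BCL,Carpi,Doplicher}. It does occur in chiral conformal theories~\cite{F94,Carpi}.

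In this article we settle the question for positive energy sectors of theories with a mass gap, under the duality assumptions of Section~\ref{secSetting}. Infinite statistics does not occur there, whatever the spectrum of the charged sector may look like. We do not even assume irreducibility. The decomposition into irreducible sectors is part of the conclusion, so continuous superselection rules are excluded as well.

Our setting is close to that of Mund~\cite{Mund}. He lifts Borchers' commutation relations~\cite{Borchers92} from the vacuum to a charged sector, using translation cocycles and the modular objects of the vacuum relative to a state of the conjugate sector. That state exists because the statistics is assumed to be finite. Our argument has a similar step, but finite statistics is its conclusion. We take the relative modular conjugation of an arbitrary charged vector, and find that Borchers' relation lifts up to an error controlled by the light-like momentum of the vector. This produces vectors of arbitrarily low energy in the composite of the charge with its mirror image. The gap then forces the composite to contain the vacuum, and finite statistics follows.

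The mirror image, defined by the modular conjugation of a wedge, is the candidate for the conjugate charge proposed by Guido and Longo~\cite{GL92}. Our energy estimate, Lemma~\ref{Pair}, is a counterpart for charged sectors of a sum rule for standard purifications in the vacuum sector, due to Ceyhan and Faulkner~\cite{CF,Faulkner}. We also need that composition preserves positivity of the energy. This was known for finite statistics~\cite{DHR}, and for dilation covariant sectors of Haag dual chiral nets~\cite{BCL}. We prove it here without these restrictions and without the gap.

The scope of the result should be stated clearly. Theories with massless particles are not covered, and in $d=2$ the chiral examples show that the gap cannot be dropped. Localizability and positivity of the energy are hypotheses, whereas~\cite{BF} derives localizability from the mass shell. Finally, our assumption (A2) below is not needed in~\cite{F81,BF}.

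\section{Setting, Hypotheses and Results}\label{secSetting}

Let $\mathcal O\mapsto\A(\mathcal O)$ be an irreducible local net of von Neumann algebras over the double cones of Minkowski space, $d\ge2$, on a separable Hilbert space $\HO\neq\mathbb C$. It is covariant under a positive energy representation $U_0$ of the translations, with a unique invariant unit vector $\Om$. We write $\omega=(\Om,\cdot\,\Om)$ and $\alpha_x=\mathrm{Ad}\,U_0(x)$.

Let $W=\{x:|x^0|<x^1\}$. From now on, all translations lie in the $(x^0,x^1)$-plane, and $x\le y$ means that $y-x$ is in the closure of $W$. Let
\[
M_x,\qquad N_x,\qquad B(x,y)
\]
be the von Neumann algebras generated by the local algebras in $W+x$, in $W'+x$, and in the slab $(W+x)\cap(W'+y)$, respectively. The algebras $N_x$ increase with $x$. We put
\[
M=M_0,\qquad N=N_0,\qquad \Nn=\bigcup_xN_x,\qquad \B=\bigcup_{x,y}B(x,y).
\]
The wedge algebras are type III factors~\cite{Driessler}, and $\Om$ is cyclic and separating for them. Let $J$ be the modular conjugation of $(M,\Om)$, and $j=\mathrm{Ad}\,J$. Borchers' theorem~\cite{Borchers92} gives
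\begin{equation}\label{eqBorchers}
J\,U_0(x)\,J=U_0(-x).
\end{equation}
Our assumptions on the vacuum sector are the following.
\begin{itemize}
\item[(A1)] Wedge duality: $N_x=M_x'$.
\item[(A2)] Reflection of slabs: $j\big(B(x,y)\big)=B(-y,-x)$.
\item[(A3)] Mass gap: the spectrum of the Hamiltonian lies in $\{0\}\cup[m,\infty)$ for some $m>0$, and its kernel is $\mathbb C\Om$.
\end{itemize}
By (A1) and Eq.~\eqref{eqBorchers}, $j(M_x)=N_{-x}$. Hence (A2) is a consequence of duality for slabs, $B(x,y)=M_x\cap N_y$. In $d=2$ this is Haag duality for double cones. Alternatively, (A1) and (A2) both hold if $J$ acts on the net as the reflection about the edge of $W$, as it does in the situation of Bisognano and Wichmann~\cite{BW}.

We call a representation $\pi$ of $\B$ on a separable Hilbert space $\K$ \emph{admissible} if it has two properties:
\begin{itemize}
\item It extends to a normal representation of each $M_x$ and of each $N_x$. The extensions are again denoted by $\pi$.
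\item The translations are implemented by a continuous unitary representation $U_\pi$ with positive energy.
\end{itemize}
Every positive energy representation of the net which is localizable in double cones or in space-like cones defines an admissible one, with the same commutant. Indeed, each wedge lies in the causal complement of such a region, and the two normal extensions agree on a slab algebra because they agree on its local generators. By the \emph{index} of $\pi$ we mean the minimal index of the subfactor $\pi(N)\subset\pi(M)'$.

\begin{Thm}[Finite Index.]\label{Main}
Assume {\rm(A1)--(A3)}. Then every admissible representation is a direct sum of irreducible representations of finite index.
\end{Thm}

For an irreducible localizable representation, the index-statistics theorem~\cite{Longo,GL92} identifies the index with $|\lambda|^{-2}$, where $\lambda$ is the statistics parameter. This holds for permutation and for braid group statistics, given Haag duality for the localization regions. We therefore obtain:

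\begin{Cor}[Finite Statistics.]
Assume {\rm(A1)--(A3)} and Haag duality for double cones (for space-like cones). Then every positive energy representation on a separable Hilbert space which is localizable in double cones (in space-like cones) is a direct sum of sectors with finite statistics.
\end{Cor}

In particular, for such theories the hypothesis of finite statistics in~\cite{Mund} is redundant. Where the Doplicher-Roberts reconstruction applies, it misses no localizable sector of positive energy.

The theorem rests on a statement which does not involve the gap. To formulate it, we need some notation. Let $e_\pm=(\pm1,1)$ be the two light-like vectors in the boundary of $W$. For a representation $U$ of the translations we write
\[
U(te_\pm)=e^{\pm itP_\pm}.
\]
Positive energy means $P_\pm\ge0$. For admissible $\pi$ we put $\R=\pi(\B)''=\pi(\Nn)''$. We always choose $U_\pi$ in $\R$ and minimal, see the Appendix. Then the spectral projections of $P_\pm^\pi$ for $[0,E]$, $E>0$, have central support $1$, and subrepresentations of $\pi$ are again admissible.

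Since $M$ and $N$ are type III factors, $\pi$ is equivalent to a representation on $\HO$ which is the identity on $N$. We call it a \emph{right form} of $\pi$. Similarly, a \emph{left form} is the identity on $M$. If $\mu$ is a left form, wedge duality gives
\begin{align}
\mu(N_y)&\subset N_y && \text{for } y\ge0,\nonumber\\
Y_\mu(x):=U_\mu(x)U_0(-x)&\in N_y && \text{for } y\ge0,\ y\ge x.\label{eqY}
\end{align}
Thus $\sigma=\pi\circ\mu$ is a representation of $\Nn$, normal on each $N_y$. By the cocycle identity for $Y_\mu$, it is covariant under
\begin{equation}\label{eqUsigma}
U_\sigma(x):=\pi\big(Y_\mu(x)\big)\,U_\pi(x)\ \in\R .
\end{equation}
For $n\in\Nn$ we put $n(x):=U_\mu(x)\,n\,U_0(-x)=Y_\mu(x)\alpha_x(n)$. Then
\begin{equation}\label{eqMove}
U_\sigma(x)\,\pi(n)=\pi\big(n(x)\big)\,U_\pi(x).
\end{equation}
Finally, for $\pi$ in right form we define the \emph{mirror image} by
\[
\bar\pi:=j\circ\pi\circ j,\qquad U_{\bar\pi}(x):=J\,U_\pi(-x)\,J .
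\]
By (A2) and Eq.~\eqref{eqBorchers}, this is an admissible representation in left form.

\begin{Prop}[Spectrum of Composites.]\label{Composite}
Assume {\rm(A1)} and {\rm(A2)}. Let $\pi$ and $\mu$ be admissible, with $\mu$ in left form, and let $\sigma=\pi\circ\mu$.
\begin{itemize}
\item[(a)] $U_\sigma$ has positive energy.
\item[(b)] If $\mu=\bar\pi$, and $q\neq0$ is a projection in $\R'$, then the spectrum of $U_\sigma$ on $q\K$ contains the origin.
\end{itemize}
\end{Prop}

\section{Proofs}

We first prove Proposition~\ref{Composite} and then Theorem~\ref{Main}. The standard facts which we use are stated in the Appendix. We begin with a quantitative form of the Reeh-Schlieder property. A vector of low energy can be approximated from far inside the wedge, at a cost which grows only with a small exponential rate.

\begin{Lem}\label{Cost}
There is a numerical constant $c$ with the following property. Let $\tau$ be a representation of $\Nn$ on a separable space $\K$, normal on each $N_x$ and covariant under a positive energy representation $U$. Let $\emptyset\ne I\subset\{+,-\}$ and $e_I=\sum_{s\in I}e_s$. Let $\eta$ be a unit vector in the spectral subspace where $P_s\le E$ for all $s\in I$, with $E>0$, and let $y$ be a translation. Then there are a constant $C$ and, for all large $L$, operators $Z_L:\HO\to\K$ such that
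\[
\tau(n)Z_L=Z_Ln\quad(n\in N_{y+Le_I}),\qquad
\|Z_L\|\le Ce^{cEL},\qquad \|Z_L\Om-\eta\|\le\tfrac14 .
\]
\end{Lem}

\begin{Proof}
We use Carleman's method for recovering an analytic function from part of its boundary values. Put $\delta=1/24$ and $\varepsilon=\delta/E$. For $L\ge\varepsilon$ let
\[
\theta=\frac1\pi\arctan\frac\varepsilon L\ \ge\ \frac{\varepsilon}{4L},\qquad
k=\frac1\theta\log\frac1\delta,\qquad Q(z)=(z-L)^{ik/\pi},
\]
with $0\le\arg(z-L)\le\pi$. The function $Q$ is bounded and analytic in the upper half plane. Its modulus is $1$ on $(L,\infty)$, $e^{-k}$ on $(-\infty,L)$, and $e^{-k(1-\theta)}$ at $i\varepsilon$. For $p\ge0$, Poisson's formula gives
\[
e^{-\varepsilon p}=\int e^{itp}\;\frac{Q(t)}{Q(i\varepsilon)}\;\frac{\varepsilon\,dt}{\pi(t^2+\varepsilon^2)} .
\]
The part $t<L$ of the integral is at most $e^{-k\theta}=\delta$ in modulus. Write the part $t>L$ as $F(p)=\int_L^\infty e^{itp}f(t)\,dt$. Then
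\[
\|f\|_1\le e^k\le\delta^{-4EL/\delta},\qquad
|F|\le1+\delta\ \text{ on }[0,\infty),\qquad
|F-1|\le2\delta\ \text{ on }[0,E].
\]

Since $N_y$ is a type III factor, there is a unitary intertwining its defining representation with $\tau$. Multiplying it by an element of $M_y$, we get an intertwiner $X$ with $\|X\Om-\eta\|\le\delta$. Put $f_+=f$, $f_-=\bar f$ and
\[
Z_L=\int U(x)\,X\,U_0(-x)\prod_{s\in I}f_s(t_s)\,dt_s,\qquad x=\sum_{s\in I}t_se_s .
\]
Only points $x\ge Le_I$ contribute, so $Z_L$ has the intertwining property. The norm bound holds with $C=\|X\|$ and $c=8\delta^{-1}\log(1/\delta)$. Finally, $Z_L\Om$ arises from $X\Om$ by applying $F(P_+)$, or $\bar F(P_-)$, or both. Hence
\[
\|Z_L\Om-\eta\|\le(1+\delta)^2\delta+(1+2\delta)^2-1\le\tfrac14 .
\]
\end{Proof}

\paragraph{Proof of Proposition~\ref{Composite}(a).}
We show that $P^\sigma_+\ge0$. The argument for $P_-^\sigma$ is the same, with complex conjugate test functions. Write $e=e_+$ and $\hat g(p)=\int g(t)e^{itp}dt$, and fix $\kappa>0$. Consider the operators
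\[
b(n,g)=\int g(t)\,\pi\big(n(te)\big)\,dt ,
\]
where $n\in\Nn$ and $g$ is a Schwartz function with $\hat g(p)=0$ for $p\ge-\kappa$. Let $\K_\kappa$ be their common kernel. By Eq.~\eqref{eqMove}, $b(n,g)U_\pi(se)=U_\sigma(se)\,b(n,g(\cdot+s))$. So $\K_\kappa$ is invariant under the spectral projections of $P^\pi_+$.

We claim that if $cE<\kappa/2$, then every unit vector $\eta$ with $P_+^\pi\le E$ has distance at most $1/4$ from $\K_\kappa$. Fix $y\ge0$ and $n\in N_y$, and define
\[
g_L(t)=g(t)\,e^{-\kappa t^2/2L}\,1_{\{t\le L\}},\qquad n_L=\int g_L(t)\,n(te)\,dt .
\]
By Eq.~\eqref{eqY}, $n_L\in N_{y+Le}$. Moreover $\pi(n_L)\to b(n,g)$ in norm as $L\to\infty$. The Gaussian factor convolves $\hat g$ with a multiple of $\sqrt L\,e^{-Lp^2/2\kappa}$. The cut at $t=L$ changes the Fourier transform by at most $\|g\|_1e^{-\kappa L/2}$. Hence $\hat g_L$ is $O(\sqrt L\,e^{-\kappa L/2})$, uniformly on $[0,\infty)$. Since $P^\mu_+\ge0$, the same bound holds for the vector $n_L\Om=\hat g_L(P_+^\mu)\,n\Om$. With $Z_L$ from Lemma~\ref{Cost}, for $\tau=\pi$ and $I=\{+\}$, we get
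\[
\|\pi(n_L)Z_L\Om\|=\|Z_L\,n_L\Om\|=O\big(\sqrt L\,e^{(cE-\kappa/2)L}\big)\ \to0 .
\]
Thus a weak cluster point $\chi_y$ of the vectors $Z_L\Om$ is annihilated by all $b(n,g)$ with $n\in N_y$, and $\|\chi_y-\eta\|\le1/4$. A weak cluster point of the $\chi_y$, as $y$ increases, proves the claim.

Let $r\in\R'$ be the projection onto the closed span of $\pi(\Nn)\K_\kappa$, and let $G\in\R$ be the spectral projection of $P_+^\pi$ for $[0,E]$. The two projections commute, and $\|(1-r)G\|\le1/4$ by the claim. So $(1-r)G=0$. Since $G$ has central support $1$, we conclude that $r=1$.

Now let $\chi\in\K_\kappa$, let $n\in\Nn$, and let $g$ be as above. By Eq.~\eqref{eqMove},
\[
\hat g(P^\sigma_+)\,\pi(n)\chi=\int g(t)\,\pi\big(n(te)\big)\,e^{itP^\pi_+}\chi\;dt .
\]
Approximate $P_+^\pi$ by step functions $\sum_lp_lG_l$, with spectral projections $G_l$ and $p_l\ge0$. The integral is then the limit of the sums $\sum_lb(n,g_l)G_l\chi$, where $g_l(t)=g(t)e^{itp_l}$. These sums vanish, because $\hat g_l(p)=0$ for $p\ge-\kappa$ and $G_l\chi\in\K_\kappa$. As $r=1$, it follows that $\hat g(P_+^\sigma)=0$. Hence $P^\sigma_+\ge-\kappa$ for every $\kappa>0$. This proves part (a).

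\medskip
The next lemma contains the approximate commutation relation, Eq.~\eqref{eqApprox}. We denote by $\mathcal P$ the natural cone of $(M,\Om)$.

\begin{Lem}\label{Pair}
Let $\pi$ be in right form and $\sigma=\pi\circ\bar\pi$. Let $\eta$ be a unit vector in the domain of $P^\pi_s$, where $s\in\{+,-\}$. Let $\xi\in\mathcal P$ induce the same state on $M$ as $\eta$. Then $\xi\in N\eta$, and
\[
(\xi,P^\sigma_s\,\xi)\ \le\ 2\,\|P^\pi_s\,\eta\| .
\]
\end{Lem}

\begin{Proof}
Take the polar decomposition $\eta=V\zeta$, with $\zeta\in\mathcal P$ and a partial isometry $V\in M$ such that $V^*V\zeta=\zeta$. Put $\bar V=j(V)\in N$. (If $\eta$ is cyclic and separating, then $\bar V^*J$ is the modular conjugation of $\eta$ relative to $\Om$.) The vector $V\bar V\zeta$ lies in $\mathcal P$ and induces the same state on $M$ as $\eta$, so it equals $\xi$. Thus
\begin{equation}\label{eqPolar}
\xi=\bar V\eta,\qquad V^*\xi=\bar V\zeta=J\eta,\qquad \bar V^*J\eta=\zeta .
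\end{equation}
Let $x\le0$ and $\epsilon(x)=\|U_\pi(x)\eta-\eta\|$. By Eq.~\eqref{eqY}, the contraction $\bar V(x)=U_{\bar\pi}(x)\bar VU_0(-x)$ is in $N$, where $\pi$ is the identity. So Eq.~\eqref{eqMove} gives
\[
U_\sigma(x)\xi=\bar V(x)\,U_\pi(x)\eta .
\]
Up to an error $\epsilon(x)$, the number $(\xi,U_\sigma(x)\xi)$ therefore equals $(\xi,\bar V(x)\eta)$. Since $\bar V(x)$ commutes with $V$, Eq.~\eqref{eqPolar} gives
\[
(\xi,\bar V(x)\eta)=\big(J\eta,\;U_{\bar\pi}(x)\bar VU_0(-x)\zeta\big)
=\big(JU_\pi(x)\eta,\;\bar VU_0(-x)\zeta\big).
\]
Up to a second error $\epsilon(x)$, this is $(J\eta,\bar VU_0(-x)\zeta)=(\zeta,U_0(-x)\zeta)$. We have shown that
\begin{equation}\label{eqApprox}
\big|(\xi,U_\sigma(x)\xi)-(\zeta,U_0(-x)\zeta)\big|\ \le\ 2\,\|U_\pi(x)\eta-\eta\| .
\end{equation}
By complex conjugation, the same holds for $x\ge0$.

Note the opposite signs of $x$ on the left hand side. Taking $x$ along $e_s$ and passing to imaginary parts, we get for $t>0$
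\[
\big(\xi,\sin(tP_s^\sigma)\,\xi\big)+\big(\zeta,\sin(tP_s^0)\,\zeta\big)\le2t\,\|P_s^\pi\eta\| .
\]
Multiply by $a^2e^{-at}$, $a>0$, and integrate over $t>0$. This yields
\[
\big(\xi,h_a(P_s^\sigma)\,\xi\big)+\big(\zeta,h_a(P_s^0)\,\zeta\big)\le2\,\|P_s^\pi\eta\|,
\qquad h_a(p)=\frac{a^2p}{a^2+p^2}.
\]
Both generators are positive, the first one by Proposition~\ref{Composite}(a). So we may drop the second term and let $a\to\infty$ by monotone convergence.
\end{Proof}

\paragraph{Proof of Proposition~\ref{Composite}(b).}
In general, no vector of $\pi$ has small $P_+$ and small $P_-$ at once. But the vector $\xi$ of Lemma~\ref{Pair} depends only on a state of $M$, and we may use two different vectors to represent that state approximately.

We may take $\pi$ in right form. Let $\varepsilon>0$, and let $G_\pm\in\R$ be the spectral projections of $P^\pi_\pm$ for $[0,\varepsilon]$. Both have central support $1$. Hence there is a non-zero partial isometry $v\in\R$, under the central support of $q$, with $v^*v\le G_+$ and $vv^*\le G_-$. Choose a unit vector $\eta_+$ in the range of $qv^*v$, and put $\eta_-=v\eta_+$. Then $\eta_\pm\in q\K$ and $\|P^\pi_\pm\eta_\pm\|\le\varepsilon$.

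By Kaplansky's density theorem, there is a contraction $n$ in some $N_y$ with
\[
\|\pi(n)\eta_+-\eta_-\|\le\varepsilon,\qquad \|\pi(n)^*\eta_--\eta_+\|\le\varepsilon .
\]
Translating both vectors by $U_\pi(-y)$ preserves the properties above, so we may assume that $n\in N$. Then $\pi(n)=n$ commutes with $M$. It follows that the states induced on $M$ by $\eta_+$ and $\eta_-$ differ by at most $2\varepsilon$ in norm. Their representatives $\xi_\pm\in\mathcal P$ therefore satisfy $\|\xi_+-\xi_-\|^2\le2\varepsilon$. By Lemma~\ref{Pair}, they lie in $q\K$ and
\[
(\xi_+,P_+^\sigma\xi_+)\le2\varepsilon,\qquad(\xi_-,P_-^\sigma\xi_-)\le2\varepsilon .
\]
Given $E>0$, the joint spectral projection of $(P^\sigma_+,P^\sigma_-)$ for $[0,E]^2$ thus does not annihilate $\xi_+$, once $\varepsilon$ is small enough. This completes the proof of the Proposition.

\medskip
From now on we assume the gap (A3). For a representation $\tau$ of $\Nn$ on $\K$, we denote by $(\iota,\tau)$ the space of bounded operators $R:\HO\to\K$ with $\tau(n)R=Rn$ for all $n\in\Nn$. Since $\Nn$ is irreducible, these are multiples of isometries.

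\begin{Lem}\label{Gap}
Let $\tau$ and $U$ be as in Lemma~\ref{Cost}. If the spectrum of $U$ contains the origin, then $(\iota,\tau)\neq0$.
\end{Lem}

\begin{Proof}
Choose $E>0$ with $cE<m$, and a unit vector $\eta$ with $P_\pm\le E$. Take $Z_L$ from Lemma~\ref{Cost}, with $I=\{+,-\}$ and $y=0$. Then $Z_L^*Z_L\in M_{(0,2L)}$. For fixed $n\in\Nn$ and large $L$,
\[
\|\tau(n)Z_L\Om\|^2=\omega(Z_L^*Z_L\;n^*n).
\]
The operator $Z_L^*Z_L$ commutes with the time translates of $n^*n$ for $|t|<2L-t_0$, where $t_0$ depends only on $n$. The cluster theorem~\eqref{eqCluster} therefore gives
\[
\|\tau(n)Z_L\Om\|^2=\|Z_L\Om\|^2\,\omega(n^*n)+O\big(e^{2(cE-m)L}\big).
\]
Let $\chi$ be a weak cluster point of the vectors $Z_L\Om$. Then $\|\chi-\eta\|\le1/4$, so $\chi\neq0$. Moreover $\|\tau(n)\chi\|\le\frac54\|n\Om\|$ for all $n\in\Nn$. Hence $n\Om\mapsto\tau(n)\chi$ extends to a non-zero element of $(\iota,\tau)$.
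\end{Proof}

\begin{Lem}\label{Total}
Let $\pi$ be admissible and $\sigma=\pi\circ\bar\pi$. Then the vectors $\pi(n)R\Om$, with $n\in N$ and $R\in(\iota,\sigma)$, are total in $\K$.
\end{Lem}

\begin{Proof}
Let $r$ be the projection onto their closed span. We first show that $r\in\R'$.

The space $(\iota,\sigma)$ is stable under $R\mapsto U_\sigma(x)RU_0(-x)$, and under smearing of this action. So the vectors $R\Om$ form a $U_\sigma$-invariant subspace, in which the vectors with compact spectrum are dense. Let $\chi$ be one of the latter, let $\chi'\perp r\K$, and let $n\in N$. Consider the function
\[
x\mapsto\big(\chi',\,U_\sigma(x)\pi(n)U_\sigma(-x)\,\chi\big).
\]
By Eq.s~\eqref{eqY} and~\eqref{eqUsigma}, $U_\sigma(x)\pi(N)U_\sigma(-x)$ is contained in $\pi(N)$ for $x\le0$, and equals $\pi(N_x)$ for $x\ge0$. So the function vanishes for $x\le0$. By Proposition~\ref{Composite}(a), it is the boundary value of a function analytic in the forward tube. Hence it vanishes identically. Thus $r\K$ is also the closed span of the vectors $\pi(N_x)R\Om$, for every $x\ge0$, and $r\in\R'$.

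Suppose that $q=1-r\ne0$. The subspace $q\K$ reduces $\sigma$ and $U_\sigma$. By Proposition~\ref{Composite}(b) and Lemma~\ref{Gap}, there is a non-zero $R\in(\iota,\sigma)$ with range in $q\K$. But $R\Om\in r\K$ by the definition of $r$, a contradiction.
\end{Proof}

\paragraph{Proof of Theorem~\ref{Main}.}
By Zorn's lemma, it suffices to find an irreducible subrepresentation of finite index in any admissible $\pi\neq0$. Let $\rho$ be a left form of $\pi$, and put $\bar\rho=\bar\pi$. Both are endomorphisms of $\Nn$ which restrict to normal endomorphisms of $N$. Further, $j\circ\rho\circ j$ is a right form of $\bar\rho$, and its mirror image is $\rho$. We may therefore apply Lemma~\ref{Total} to $\pi$ and to $\bar\pi$. This gives two facts:
\begin{itemize}
\item[(i)] There is an isometry $R\in(\iota,\rho\bar\rho)$.
\item[(ii)] The ranges of the operators $\bar\rho(n)\bar R$, with $n\in N$ and $\bar R\in(\iota,\bar\rho\rho)$, are total in $\HO$.
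\end{itemize}
Both $\rho$ and $\bar\rho$ act trivially on the slab algebras $B(0,y)$, which generate $M$. Hence $R$ and all $\bar R$ lie in $M'=N$.

We claim that $R^*\rho(\bar R)\ne0$ for some $\bar R$. Otherwise we would have
\[
R^*\rho\big(\bar\rho(n)\bar R\big)=n\,R^*\rho(\bar R)=0
\]
for all $n\in N$ and all $\bar R$. Then $R^*\rho(s)=0$, where $s\in N$ is the range projection of $\bar\rho(n)\bar R$. By (ii), these projections have supremum $1$. Since $\rho$ is normal, $R$ would vanish.

So we may fix an isometry $\bar R$ with $T:=R^*\rho(\bar R)\neq0$. The intertwining relations show that $T\in N\cap\rho(\Nn)'$. The map
\[
\mathcal E(a)=\rho\big(\bar R^*\bar\rho(a)\bar R\big),\qquad a\in N,
\]
is a normal conditional expectation onto $\rho(N)$. Using $1\ge RR^*$ and $R^*\rho\bar\rho(a)=aR^*$, we get
\begin{equation}\label{eqPP}
\mathcal E(a^*a)\ \ge\ \rho(\bar R)^*\,\rho\bar\rho(a)^*\,RR^*\,\rho\bar\rho(a)\,\rho(\bar R)\ =\ T^*a^*a\,T .
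\end{equation}
Write $T=|T^*|v$. Let $q\ne0$ be a spectral projection of $|T^*|$ for an interval $[t,\infty)$ with $t>0$, and put $h=|T^*|^{-1}q$. The operators $q$, $h$ and $v$ lie in $N\cap\rho(\Nn)'$, and $hT=qv$. For positive $a\in qNq$, Eq.~\eqref{eqPP} gives $\mathcal E(hah)\ge v^*av$. Conjugating with $qv$, we obtain
\[
\mathcal E(hah)\,q\ \ge\ a .
\]
The left hand side is a normal positive $\rho(N)$-bimodule map from $qNq$ to $\rho(N)q$. Its value at $q$ is a scalar, because $N$ is a factor. After normalization it is a conditional expectation which satisfies a Pimsner-Popa bound. Hence $\rho(N)q\subset qNq$ has finite index.

This is the subfactor which defines the index of the subrepresentation $\rho(\cdot)q$ of $\pi$. Its relative commutant is finite dimensional, and it contains the commutant of that subrepresentation. So the subrepresentation is a finite direct sum of irreducible ones, each of finite index. This completes the proof of the Theorem.

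\appendix
\renewcommand{\theequation}{\thesection.\arabic{equation}}
\setcounter{equation}{0}
\section{Standard Forms, Positive Generators and the Index}

We collect the general results used above.

\emph{Natural cone}~\cite{Araki,Haagerup}. Let $M$ have a cyclic and separating vector, with modular conjugation $J$ and natural cone $\mathcal P$. The vectors of $\mathcal P$ are fixed by $J$, and $\mathcal P$ is stable under $aJaJ$ for $a\in M$. Each normal state $\varphi$ has a unique representative $\xi_\varphi\in\mathcal P$, and
\[
\|\xi_\varphi-\xi_\psi\|^2\le\|\varphi-\psi\| .
\]
Every vector has the form $V\zeta$, with $\zeta\in\mathcal P$ and a partial isometry $V\in M$ whose initial projection is the support of $\zeta$ in $M$.

\emph{Borchers-Arveson theorem}~\cite{Borchers66,Arveson}. Suppose that a one-parameter automorphism group of a von Neumann algebra $\R$ is implemented by a unitary group with positive generator. Then it is implemented by a unique group in $\R$ whose generator is positive and minimal. Minimality means that the spectral projections for $[0,E]$, $E>0$, have central support $1$. We apply this to the translations along $e_+$ and $-e_-$. By uniqueness, each of the two minimal groups is invariant under the other flow. So they commute, and together they define $U_\pi$.

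\emph{Cluster theorem}~\cite{F85}. Assume (A3). If $a$ commutes with the time translates of $b$ for $|t|<t_1$, where $a$ and $b$ are bounded operators on $\HO$, then
\begin{equation}\label{eqCluster}
|\omega(ab)-\omega(a)\omega(b)|\le e^{-mt_1}\,\|a\|\,\|b\| .
\end{equation}

\emph{Pimsner-Popa bound}~\cite{PP,Longo}. Let $\mathcal E$ be a normal conditional expectation for an inclusion of infinite factors. It has finite index if and only if there is a $\gamma>0$ with $\mathcal E(a)\ge\gamma a$ for all positive $a$. In that case the relative commutant is finite dimensional, and the inclusions reduced by its projections have finite index.

\end{document}
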